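\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sub}{\par\refstepcounter{subsection}\textbf{\thesubsection}\ }
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\title{Projectivity of the discrete series of $\GL_n$\\ over reductive subgroups}
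\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $F$ be a $p$-adic field, $\pi$ a square-integrable representation of $\GL_n(F)$ and $H$ a proper connected reductive subgroup. We show that the restriction of $\pi$ to $H$ is projective modulo the center, with a single family of exceptions: $n=2m$, $\pi=\St_2(\rho)$ and $H$ is the symplectic group or its similitude group. For $H=\GL_{n-1}$ this is a theorem of Chan and Savin. We also treat the exceptions. As a result, if $H\subsetneq\SL_n(F)$, $\sigma$ is irreducible and $i\ge1$, then $\Ext^i_H(\pi,\sigma)=0$ except for
\[\Ext^1_{\Sp_{2m}(F)}(\St_2(\rho),\C)=\C.\]
\end{abstract}
\textbf{Keywords:} Branching laws, Ext-groups, Discrete series, $p$-adic groups

\section{Introduction}
Let $F$ be a non-archimedean local field of characteristic $0$ and let $G=\GL_n(F)$, $n\ge2$, with center $Z$. We identify algebraic groups with their $F$-points. All representations are smooth and complex. Up to a twist, an irreducible essentially square-integrable representation of $G$ is a generalized Steinberg representation $\pi=\St_k(\rho)$, where $n=km$ and $\rho$ is a unitary cuspidal representation of $\GL_m(F)$. We denote its central character by $\omega$. For a closed subgroup $H\supseteq Z$ we let $\Rep(H,\omega)$ be the category of representations of $H$ on which $Z$ acts by $\omega$.

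Prasad \cite{Pr1} proposed to study the branching from $G$ to $H$ through all the groups $\Ext^i_H(\pi,\sigma)$. Their Euler characteristic is often computable, and it gives the multiplicity $\dim_\C\Hom_H(\pi,\sigma)$ when the higher groups vanish. The strongest form of vanishing is that $\pi|_H$ is projective. This holds for every $H$ if $\pi$ is cuspidal. The basic non-cuspidal example is the following.

\begin{theorem}[Chan--Savin, \cite{CS2}]\label{T:CS}
An essentially square-integrable representation of $\GL_n(F)$ is projective as a representation of $\GL_{n-1}(F)$.
\end{theorem}

In \cite[\S1]{Ch}, Chan raised the problem of classifying, for a general pair $(G,H)$, the irreducible representations with projective restriction, and he solved it for $(\GL_n,\GL_{n-1})$. The expectation that projectivity occurs well beyond this pair is discussed in \cite{Pr2}. Vanishing results are known for tempered Gan--Gross--Prasad pairs \cite{Chen}. For the symplectic and the linear symmetric pair, Yang \cite{Ya} computed $\Ext^i_H(\pi,\C)$ for all discrete series $\pi$.

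We solve the problem for the discrete series of $\GL_n$ and all connected reductive subgroups. We do not assume that $H$ is spherical or that multiplicities are finite.

\begin{theorem}\label{T:main}
Let $H$ be a connected reductive subgroup with $Z\subseteq H\subsetneq G$ and let $\pi=\St_k(\rho)$. Then $\pi|_H$ is projective in $\Rep(H,\omega)$, unless $k=2$ and $H$ is conjugate to $\GSp_n(F)$. In this last case it is not projective.
\end{theorem}

The failure in the exceptional case is as small as possible.

\begin{theorem}\label{T:exception}
Let $n=2m\ge4$, let $\sigma$ be an irreducible representation of $\Sp_{2m}(F)$ and let $i\ge1$. Then
\[\Ext^i_{\Sp_{2m}(F)}(\St_2(\rho),\sigma)\cong\begin{cases}\C&\text{if $i=1$ and $\sigma$ is trivial,}\\0&\text{otherwise.}\end{cases}\]
\end{theorem}

The case of trivial $\sigma$ is covered by \cite{Ya}, and we include the short computation.

\begin{corollary}\label{C:main}
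Let $H\subsetneq\SL_n(F)$ be connected reductive and not conjugate to $\Sp_n(F)$. Every essentially square-integrable representation of $G$ is projective as a representation of $H$.
\end{corollary}

Theorem \ref{T:main} applies for instance to all Levi subgroups, to the subgroups $\GL_{n/d}(E)$ for field extensions $E/F$ of degree $d>1$, and to orthogonal groups. It applies to the discrete series and arbitrary $\sigma$, so in all these branching problems a finite multiplicity equals the Euler characteristic.

The proof has three steps. The first is a vanishing criterion, Theorem \ref{T:criterion}. On the building of $H$, the identity of $\pi$ is an alternating sum of idempotents attached to cells. Such sums go back to Schneider--Stuhler \cite{SS} and Meyer--Solleveld \cite{MS}, see also \cite{BKV}. We group the terms according to a Busemann function, as in the Morse theory of Bestvina--Brady \cite{BB}. This shows that higher Ext-groups are controlled by the Jacquet modules of $\pi$ along one closed hemisphere at infinity. The opposite hemisphere plays no role, so that the criterion applies to non-unitary $\sigma$.

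The second step treats subgroups acting irreducibly on $F^n$. Let $h_G(\lambda)$ and $h_H(\lambda)$ be the half-sums of the roots which are positive on a cocharacter $\lambda$, evaluated at $\lambda$. The criterion reduces projectivity to the inequality
\begin{equation}\label{E:intro}2h_H(\lambda)<(1+\tfrac1m)h_G(\lambda)\end{equation}
for the non-central $\lambda$ along which $\pi$ has a non-zero Jacquet module. Here the inequality fails only for the symplectic group and $k=2$. Inequalities of this kind were classified by Benoist--Kobayashi \cite{BK}, and we give a direct proof of the one we need.

The third step treats the Levi subgroups $\GL_p\times\GL_q$, $p\ge q$. For these (\ref{E:intro}) is false in general. We use Theorem \ref{T:CS} to show that only those $\sigma$ matter whose Zelevinsky segments have length at most $q+1$. For such $\sigma$ a weaker inequality suffices, and this one always holds.

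Theorem \ref{T:CS} is thus an input and is not reproved. It is the reason why we do not treat inner forms of $\GL_n$.

\section{Preliminaries}
\counterwithin{theorem}{subsection}
Throughout, $H$ is connected reductive with $Z\subseteq H\subseteq G$, and $\pi=\St_k(\rho)$. Parabolic induction $\Ind_P^H$ and the Jacquet functor $J_P$ are normalized. Unless the group does not contain $Z$, Ext-groups are taken in the category with central character $\omega$ on $Z$.

\sub\label{S:hom}
Representations compactly induced from open subgroups which are compact modulo $Z$ are projective, and they generate $\Rep(H,\omega)$. By the Mackey formula, projectivity is therefore preserved by restriction to a closed subgroup containing $Z$, and to a reductive subgroup meeting $Z$ in a finite group. The category $\Rep(H,\omega)$ has finite cohomological dimension. If $P=LN$ is a parabolic subgroup of $H$ and $\tau\in\Rep(L,\omega)$ has finite length, then
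\begin{equation}\label{E:frob}
\Ext^i_H(V,\Ind_P^H\tau)\cong\Ext^i_L(J_PV,\tau)\cong H_i(L/Z,J_PV\otimes\tau^\vee)^*.
\end{equation}
We use two standard consequences of the finiteness of Hecke algebras over the Bernstein center.

(A) A finitely generated $V$ with $\Ext^i_H(V,\sigma)=0$ for all $i\ge1$ and all irreducible $\sigma$ is projective, see \cite[Appendix]{CS1} and \cite[\S4]{Pr2}.

(B) Let $\tau\in\Rep(L,\omega)$ be irreducible. If no irreducible subquotient of $V\in\Rep(L,\omega)$ has the cuspidal support of $\tau$, then $H_*(L/Z,V\otimes\tau^\vee)=0$. Indeed, homology commutes with unions, and by Nakayama's lemma each finitely generated subrepresentation of $V$ is killed by an element of the Bernstein center which acts as $1$ on $\tau$.

\sub
Fix a maximal split torus $S$ of $H$, which we may take to be diagonal. Levi subgroups of $H$ will contain $S$. Let $\fa\subseteq\R^n$ be the trace zero part of $X_*(S)\otimes\R$. We identify $\fa$ with its dual by the standard inner product, which is invariant under the Weyl group of $H$. For a Levi subgroup $M$ let $\fa_M\subseteq\fa$ be the subspace given by the split center of $M$.

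For $\lambda\in\fa$ let $Q_\lambda=G_\lambda U_\lambda$ be the parabolic subgroup of $G$ whose Levi factor centralizes $\lambda$ and whose radical has the $\lambda$-positive weights. Then $P_\lambda=Q_\lambda\cap H$ is parabolic in $H$, with Levi factor $H_\lambda=G_\lambda\cap H$. We set
\[h_H(\lambda)=\tfrac12\sum_{(\beta,\lambda)>0}(\beta,\lambda),\]
where $\beta$ runs with multiplicity through the weights of $S$ on $\fh=\mathrm{Lie}(H)$. We define $h_G$ in the same way using $\mathfrak{gl}_n$.

If $\kappa\in\Rep(M,\omega)$ has central character $\omega_\kappa$, its exponent $\ex(\kappa)\in\fa_M$ is defined by $|\omega_\kappa(\lambda(\varpi))|=|\varpi|^{(\ex(\kappa),\lambda)}$ for central cocharacters $\lambda$, where $\varpi$ is a uniformizer. We use the same terminology for characters of subtori of $S$.

\sub\label{S:seg}
We recall some results of \cite{Ze}. For a segment $\Delta$ consisting of $\ell(\Delta)$ cuspidal representations, $\langle\Delta\rangle$ denotes the associated Zelevinsky representation. It is generic only if $\ell(\Delta)=1$. Its Jacquet modules along maximal parabolic subgroups are $0$ or of the form $\langle\Delta_1\rangle\otimes\langle\Delta_2\rangle$ with $\ell(\Delta_1)+\ell(\Delta_2)=\ell(\Delta)$. Call the mean of the real exponents of the members of $\Delta$ its center. Every irreducible representation of a general linear group is a quotient of a product $\langle\Delta_1\rangle\times\dots\times\langle\Delta_t\rangle$ with non-decreasing centers. This is the contragredient form of the Zelevinsky classification.

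Let $\cL$ be the set of non-zero $\lambda\in\fa$ all of whose eigenvalues on $F^n$ have multiplicity divisible by $m$. For $\lambda\ne0$ the module $\pi_{U_\lambda}$ vanishes unless $\lambda\in\cL$. If the eigenvalues have multiplicities $k_1m,\dots,k_tm$, in decreasing order of the eigenvalues, then
\[J_{Q_\lambda}\pi=\bigotimes_i\St_{k_i}(\rho)|\det|^{c_i},\qquad c_i=\tfrac12\Big(\sum_{j>i}k_j-\sum_{j<i}k_j\Big).\]
Its exponent takes the value $h_G(\lambda)/m$ on $\lambda$. Consider the representation $W_\lambda=\pi_{U_\lambda}\otimes\delta_{P_\lambda}^{-1/2}$ of $H_\lambda$. For $\lambda\in\cL$, the intersection of $S$ with the center of $G_\lambda$ acts on $W_\lambda$ by a character, whose exponent takes on $\lambda$ the value
\begin{equation}\label{E:e}e(\lambda)=(1+\tfrac1m)h_G(\lambda)-h_H(\lambda).\end{equation}

\sub
Let $X$ be the extended building of $H/Z$. By \cite{La} there is an $H$-equivariant embedding of $X$ into the building of $\mathrm{PGL}_n$ which maps each apartment affinely into an apartment, compatibly with the inclusion of split tori. With the metric given by $\fa$, the space $X$ is a proper CAT(0) space, on which $H/Z$ acts properly and cocompactly.

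A \emph{cell} is a non-empty intersection of a facet of $X$ with a facet of the building of $\mathrm{PGL}_n$. In each apartment the cells are the faces of a locally finite hyperplane arrangement, and they are relatively open bounded polytopes. There are finitely many $H$-orbits of cells. For $\lambda\ne0$ let $\xi_\lambda\in\partial X$ be the point at infinity of the apartment of $S$ in the direction $\lambda$. Its stabilizer is $P_\lambda$. For $\xi=h\xi_\lambda$ we set $U_\xi=hU_\lambda h^{-1}$.

For $x\in X$ and an integer $r\ge1$ let $K_x^r=1+\Lambda_x^r$ be the Moy--Prasad subgroup of $G$. In the coordinates of an apartment containing $x$,
\[\Lambda_x^r=\{Y\in M_n(F):\mathrm{val}(Y_{ij})+x_i-x_j>r\text{ for all }i,j\}.\]
Let $e_x^r$ be the projector of $\pi$ onto its $K_x^r$-fixed vectors. It depends only on the cell $C$ of $x$, and we also write $e_C^r$. We drop $r$ when it is fixed. If $x$ is in the closure of the cell of $y$, then $K_x\subseteq K_y$. As $y$ moves along a ray towards $\xi$, the group $K_y$ eventually contains any given compact subgroup of $U_\xi$.

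For a cell $C$ and $o\in X$, let $C_o$ be the cell containing $x+\varepsilon(o-x)$ for $x\in C$ and small $\varepsilon>0$. This is computed in an apartment containing $C$ and $o$, and does not depend on $x$.

\begin{lemma}\label{L:convex}
Let $v\in\pi$ be fixed by $K_o$. Then $e_xv=e_xe_yv$ for $y\in[o,x]$, and $e_Cv=e_{C_o}v$ for every cell $C$.
\end{lemma}
\begin{proof}
This is well known, \emph{cf.} \cite[\S I.3]{SS}. Entry by entry one sees that $\Lambda_y=(\Lambda_y\cap\Lambda_x)+(\Lambda_y\cap\Lambda_o)$. Comparing volumes gives $K_y=(K_y\cap K_x)(K_y\cap K_o)$. Hence $e_yv$ is the average of $v$ over $K_y\cap K_x$. The first claim follows, and so does the second, since $K_x\subseteq K_y$ for $x\in C$ and $y\in C_o$.
\end{proof}

\sub
We write $\chi_c$ for the Euler characteristic with compact supports of semialgebraic sets, see \cite[Chapter 4]{vdD}. It is additive, and it equals $(-1)^d$ on a non-empty relatively open convex set of dimension $d$. It vanishes on half-open intervals, and hence on every set which has a semialgebraic map whose fibers are half-open intervals or empty. In particular, if a hyperplane properly cuts a relatively open convex polyhedron, then the part lying in a closed half-space has $\chi_c=0$.

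\section{A vanishing criterion}
For $r\ge1$ let $\pi_r=\sum_{x\in X}e^r_x\pi$. These are finitely generated $H$-subrepresentations, since $\pi$ is admissible, and their increasing union is $\pi$.

\sub
We first reduce projectivity to the vanishing of Ext-groups.

\begin{lemma}\label{L:sum}
The restriction $\pi|_H$ is a direct sum of finitely generated representations.
\end{lemma}
\begin{proof}
We claim that there is an $R$ such that for all $o,x\in X$ there is an $x'\in X$ with $d(o,x')\le R$ and
\[\Lambda^r_{x'}\subseteq\Lambda_x^r+\Lambda_o^{r+1}\quad\text{for all }r.\]
Work in an apartment containing $o$ and $x$. It suffices that $\alpha(x')\le\max(\alpha(x),\alpha(o)-1)$ for all the functions $\alpha(y)=y_i-y_j$. This system of inequalities has the solution $x$, and $o$ violates each inequality by at most $1$. By Hoffman's error bound \cite{Ho} it has a solution within a distance $R$ of $o$, where $R$ depends only on the linear forms $\alpha$ on $\fa$. This proves the claim.

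Choose an integer $D$ such that $\Lambda_{x'}^r\subseteq\Lambda_o^{r-D}$ whenever $d(o,x')\le R$, and let $r>2D$. Then $K_o^{r-D}/K_o^{r+1}\cong\Lambda_o^{r-D}/\Lambda_o^{r+1}$ is abelian, so $e_o^{r+1}\pi$ is spanned by its eigenvectors. Let $v$ be one of them and suppose that $e_x^rv\ne0$ for some $x\in X$. The character of $v$ is then trivial on $\Lambda_x^r\cap\Lambda_o^{r-D}$. Since
\[\Lambda_{x'}^r\subseteq(\Lambda_x^r\cap\Lambda_o^{r-D})+\Lambda_o^{r+1},\]
the vector $v$ is fixed by $K_{x'}^r$ and lies in $\pi_r$. If on the other hand $e_x^rv=0$ for all $x$, then $v$ is orthogonal to $\pi_r$ for the invariant inner product of $\pi$. Hence $\pi_{r+1}=\pi_r\oplus(\pi_{r+1}\cap\pi_r^\perp)$ for all $r>2D$.
\end{proof}

Suppose that $\pi|_H$ is not projective. By Lemma \ref{L:sum} and (A), there is a largest $i_0\ge1$ such that $\Ext^{i_0}_H(\pi,\sigma)\ne0$ for some irreducible $\sigma$. We call such a $\sigma$ \emph{extremal}. The functor $\Ext_H^{i_0}(\pi,-)$ is right exact on representations of finite length. Therefore
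\begin{equation}\label{E:extremal}
\Ext^{i_0}_H(\pi,I)\ne0\quad\text{if $I$ has finite length and an extremal quotient.}
\end{equation}

\sub
Fix a parabolic subgroup $P=LN$ of $H$ and $\eta\in\fa$ with $P\subseteq P_\eta$. Let $b\colon X\to\R$ be $-\|\eta\|$ times a Busemann function of $\xi_\eta$, and let $b=0$ if $\eta=0$. The function $b$ is concave and is affine on closed cells. An element of $P$ changes $b$ by a constant. On the apartment of $S$ its linear part is $(\eta,-)$.

Let $\Omega\subseteq\partial X$ be the set of $\xi$ such that $b$ is bounded below on the rays towards $\xi$. By concavity this means that $b\ge b(o)$ on $[o,\xi)$, for any base point $o$. So $\Omega$ is closed and $P$-stable. By the Bruhat decomposition,
\[\Omega=P\cdot\{\xi_\lambda:\lambda\ne0,\ (\lambda,\eta)\ge0\}.\]
Let $\Pi$ be the $P$-subrepresentation of those $v\in\pi$ which have image $0$ in $\pi_{U_\xi}$ for all $\xi\in\Omega$.

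\begin{lemma}\label{L:finite}
Let $v\in\Pi$, $c\in\R$ and $r\ge1$. Only finitely many cells $C$ meeting $\{b\ge c\}$ satisfy $e_C^rv\ne0$.
\end{lemma}
\begin{proof}
Increasing $r$ makes the claim stronger, so we may assume that $v$ is fixed by $K_o$ for some $o\in X$. Suppose that $x_j$ tends to infinity with $b(x_j)\ge c$ and $e_{x_j}v\ne0$. After passing to a subsequence, the segments $[o,x_j]$ converge to a ray $[o,\xi)$, and $\xi\in\Omega$ by concavity. As $v\in\Pi$, there is a point $y$ on this ray with $e_yv=0$. Choose $y_j\in[o,x_j]$ converging to $y$. For large $j$ we have $K_y\subseteq K_{y_j}$, so $e_{y_j}v=0$. Lemma \ref{L:convex} gives $e_{x_j}v=0$, a contradiction.
\end{proof}

Now fix $r$.

\begin{lemma}\label{L:euler}
Let $v$ be fixed by $K_o$. Let $X_0\ni o$ be the intersection of a closed ball with a set $\{b\ge c\}$. Then
\[\sum_C\chi_c(C\cap X_0)\,e_Cv=v.\]
\end{lemma}
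\begin{proof}
For a cell $D$, let $A_D$ be the set of $x\in X_0\setminus\{o\}$ whose cell $C$ satisfies $C_o=D$. By Lemma \ref{L:convex} the sum is $v+\sum_D\chi_c(A_D)e_Dv$. The set $A_D$ lies in $\overline D$, hence in an apartment containing $o$. Parametrize a ray in this apartment by the distance from $o$. Since $D$ is relatively open and convex and $X_0$ is compact and convex, the ray meets $A_D$ in an interval $(s,t]$ or not at all. Thus $\chi_c(A_D)=0$.
\end{proof}

The \emph{bottom} of a cell $C$ is the face $E$ such that $\overline E$ is the set on which $b|_{\overline C}$ is minimal. For a cell $E$ on which $b$ is constant we set
\[T_E=\sum_{C\text{ with bottom }E}(-1)^{\dim C}e_C.\]
This is a finite sum, and $pT_Ep^{-1}=T_{pE}$ for $p\in P$.

\begin{lemma}\label{L:morse}
If $v$ is fixed by $K_o$ and $b(E)<b(o)$, then $T_Ev=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:convex} it suffices to show, for each cell $D$, that
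\begin{equation}\label{E:morse}\sum(-1)^{\dim C}=0,\end{equation}
where $C$ runs through the cells with bottom $E$ and $C_o=D$. Assume that there is such a cell, and work in an apartment containing $D$ and $o$. Then $o$ lies in the affine span of $D$. Let $\tilde b$ be the affine function on this span which agrees with $b$ on $D$. By concavity, $\tilde b(o)\ge b(o)>b(E)$.

Divide the affine span of $D$ by that of $E$. In the resulting vector space, $\overline D$ generates a pointed cone $\Gamma$ with non-empty interior. The function $\tilde b-b(E)$ becomes a linear form $l$, and $o$ becomes a vector $u$ with $l(u)>0$. The faces $C$ of $\overline D$ with $E\subseteq\overline C$ correspond to the relatively open faces $\Gamma_C$ of $\Gamma$, and $\dim\Gamma_C=\dim C-\dim E$. The cell $C$ has bottom $E$ if and only if $l$ is positive on all extreme rays of $\overline{\Gamma_C}$. Moreover $C_o=D$ if and only if $y+\varepsilon u$ is interior to $\Gamma$ for $y\in\Gamma_C$ and small $\varepsilon>0$.

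Subtract from $l$ a small linear form which is positive on $\Gamma\setminus\{0\}$. We obtain $l'$ with $l'(u)>0$, which vanishes on no extreme ray and is positive on the same extreme rays as $l$. Now $\chi_c(\Gamma_C\cap\{l'\ge0\})$ is $(-1)^{\dim\Gamma_C}$ if $C$ has bottom $E$, and is $0$ otherwise. Up to sign, the sum (\ref{E:morse}) is therefore the Euler characteristic of
\[\{y\in\Gamma:\ l'(y)\ge0,\ y+\varepsilon u\text{ is interior to $\Gamma$ for small }\varepsilon>0\}.\]
A line $y+\R u$ meets this set in an interval $[s,t)$, with $t\le\infty$, or not at all. So the Euler characteristic is $0$.
\end{proof}

\begin{prop}\label{P:factor}
The map $J_P(\Pi\cap\pi_r)\to J_P\pi$ factors through a projective object of $\Rep(L,\omega)$.
\end{prop}
\begin{proof}
Let $v\in\Pi\cap\pi_r$ and write $v=\sum_jv_j$ with $v_j$ fixed by $K_{o_j}$. Choose $c<\min_jb(o_j)$. By Lemma \ref{L:morse} we have $T_Ev=0$ if $b(E)<c$. By Lemma \ref{L:finite} only finitely many of the other $T_Ev$ are non-zero.

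Take a ball which contains the $o_j$ and all cells $C$ meeting $\{b\ge c\}$ with $e_Cv\ne0$. Applying Lemma \ref{L:euler} to each $v_j$ gives
\[v=\sum_C\chi_c(C\cap\{b\ge c\})\,e_Cv=\sum_{C\subseteq\{b\ge c\}}(-1)^{\dim C}e_Cv=\sum_ET_Ev.\]
So the inclusion of $\Pi\cap\pi_r$ in $\pi$ is the composition of the $P$-maps
\[\Pi\cap\pi_r\longrightarrow\bigoplus_ET_E\pi\longrightarrow\pi,\qquad v\mapsto(T_Ev)_E,\quad(w_E)_E\mapsto\sum_Ew_E.\]
The middle term is a sum of representations compactly induced from the stabilizers of cells in $P$. These are open in $P$ and compact modulo $Z$. Its Jacquet module is then a sum of representations compactly induced from their images in $L$, and is projective.
\end{proof}

\sub
We can now prove the criterion.

\begin{theorem}\label{T:criterion}
Let $P=LN\subseteq P_\eta$ and let $\tau\in\Rep(L,\omega)$ be irreducible. Assume that $\Ext^i_H(\pi,\Ind_P^H\tau)\ne0$ for some $i\ge1$. Then there are a representative $(M,\kappa)$ of the cuspidal support of $\tau$, with $M\subseteq L$, and a vector $\lambda\in\cL\cap\fa_M$ such that
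\[(\lambda,\eta)\ge0\quad\text{and}\quad(\ex(\kappa),\lambda)=e(\lambda).\]
\end{theorem}
\begin{proof}
By Proposition \ref{P:factor} and passage to the limit over $r$, the map
\[H_i(L/Z,J_P\Pi\otimes\tau^\vee)\to H_i(L/Z,J_P\pi\otimes\tau^\vee)\]
is zero. Its target is non-zero by (\ref{E:frob}). Hence $H_i(L/Z,J_P(\pi/\Pi)\otimes\tau^\vee)\ne0$. By (B), some irreducible subquotient of $J_P(\pi/\Pi)$ has the cuspidal support of $\tau$. So there are a parabolic subgroup $P'\subseteq P$ with Levi factor $M$ and a representative $(M,\kappa)$ of this support such that $\kappa$ is a subquotient of $J_{P'}(\pi/\Pi)$.

Only finitely many groups $Q_\lambda$ occur for non-zero $\lambda$ with $(\lambda,\eta)\ge0$. Choose such vectors $\lambda_1,\dots,\lambda_s$ representing them. The set
\[Y_j=\{h\in P_{\lambda_j}\backslash H:h^{-1}\xi_{\lambda_j}\in\Omega\}\]
is closed and $P$-stable. Let $V_j$ be the quotient of $\Ind_{P_{\lambda_j}}^HW_{\lambda_j}$ given by restricting functions to $Y_j$. Frobenius reciprocity gives a $P$-map $\pi\to\bigoplus_jV_j$, and its kernel is $\Pi$ by definition. So $\kappa$ is a subquotient of some $J_{P'}V_j$.

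The $P'$-orbits in $Y_j$ are represented by points $\xi_\lambda\in\Omega$ with $\lambda$ a Weyl conjugate of $\lambda_j$. In particular $(\lambda,\eta)\ge0$. The proof of the Geometric Lemma \cite[Theorem 5.2]{BZ} filters $J_{P'}V_j$ by these orbits, with graded pieces
\[\Ind_{M\cap P_\lambda}^M\big(J_{P'\cap H_\lambda}W_\lambda\big).\]
Since $\kappa$ is cuspidal, the piece in which it occurs has $M\subseteq H_\lambda$, that is, $\lambda\in\fa_M$. It also has $W_\lambda\ne0$, so $\lambda\in\cL$. Comparing the actions of the intersection of $S$ with the center of $G_\lambda$ gives $(\ex(\kappa),\lambda)=e(\lambda)$ by (\ref{E:e}).
\end{proof}

\section{Irreducible subgroups}
\sub\label{S:polytope}
Let $M$ be a Levi subgroup of $H$. For a parabolic subgroup $P$ with Levi factor $M$, let $\varrho_P\in\fa_M$ be half the sum of the weights of the split center of $M$ on the radical of $P$. Let $\cC_M$ be the convex hull of all $\varrho_P$. The maximum of $(-,\lambda)$ on $\cC_M$ is $h_H(\lambda)$ for $\lambda\in\fa_M$. It is attained at $\varrho_P$ if and only if $P\subseteq P_\lambda$.

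For a root $\alpha\in\fa_M$, let $M_\alpha$ be the centralizer of $\alpha^\perp\subseteq\fa_M$. Let $\varrho_\alpha$ be half the sum of the weights which are positive multiples of $\alpha$. We use the following theorem of Silberger \cite{Si}. If $\kappa$ is an irreducible cuspidal representation of $M$ whose parabolic induction to $M_\alpha$ is reducible, then
\begin{equation}\label{E:sil}|(\ex(\kappa),\alpha)|\le(\varrho_\alpha,\alpha).\end{equation}
Indeed, a non-zero point of reducibility is the end of a complementary series. The Langlands quotient there is unitarizable up to a twist, and (\ref{E:sil}) expresses that its matrix coefficients are bounded.

The nearest point construction in the next lemma is a variant of Langlands' lemma. A similar device is used in \cite{SV}.

\begin{lemma}\label{L:polytope}
Let $\kappa\in\Rep(M,\omega)$ be irreducible cuspidal. Let $\gamma_0$ be the point of $\cC_M$ nearest to $\ex(\kappa)$ and put $\mu=\ex(\kappa)-\gamma_0$. For every parabolic subgroup $P$ with Levi factor $M$ there is a $P'\subseteq P_{-\mu}$ with Levi factor $M$ and $\Ind_P^H\kappa\cong\Ind_{P'}^H\kappa$.
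\end{lemma}
\begin{proof}
We first show that $(\varrho_{P''},\alpha)\ge(\varrho_\alpha,\alpha)$ whenever $\alpha$ is positive for $P''$. Group the weights $\beta$ which are not proportional to $\alpha$ according to their restriction to $\alpha^\perp$. Each group consists of the weights of a representation of $M_\alpha$, so the numbers $(\beta,\alpha)$ in it add up to $0$. The $P''$-positive weights of a group are those for which $(\beta,\alpha)$ exceeds some bound. Their contribution is therefore non-negative, which gives the inequality.

The point $\gamma_0$ maximizes $(-,\mu)$ on $\cC_M$. So it is a convex combination of vertices $\varrho_{P''}$ with $P''\subseteq P_\mu$. If $(\alpha,\mu)>0$, then $\alpha$ is positive for all these $P''$, and hence
\[(\ex(\kappa),\alpha)>(\gamma_0,\alpha)\ge(\varrho_\alpha,\alpha).\]
By (\ref{E:sil}) the induction of $\kappa$ to $M_\alpha$ is irreducible.

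If $P\not\subseteq P_{-\mu}$, then some simple root $\alpha$ of $P$ has $(\alpha,\mu)>0$. By induction in stages, replacing $P$ by the adjacent parabolic subgroup across $\alpha$ does not change $\Ind_P^H\kappa$. This lowers the number of positive roots with $(\alpha,\mu)>0$, and we conclude by induction.
\end{proof}

\begin{prop}\label{P:ineq}
If $h_H(\lambda)<e(\lambda)$ for all $\lambda\in\cL$, then $\pi|_H$ is projective.
\end{prop}
\begin{proof}
Otherwise let $\sigma$ be extremal. It is a quotient of some $\Ind_P^H\kappa$ with $\kappa$ cuspidal, and by Lemma \ref{L:polytope} we may assume $P\subseteq P_{-\mu}$. By (\ref{E:extremal}) and Theorem \ref{T:criterion} with $\eta=-\mu$, there is a $\lambda\in\cL\cap\fa_M$ with $(\mu,\lambda)\le0$ and
\begin{equation}\label{E:chain}e(\lambda)=(\gamma_0,\lambda)+(\mu,\lambda)\le h_H(\lambda).\end{equation}
This contradicts the assumption.
\end{proof}

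\sub
We now check the inequality.

\begin{lemma}\label{L:half}
Assume that $H$ acts irreducibly on $V=F^n$ and is conjugate neither to $G$ nor to $\GSp_n(F)$. Then $2h_H\le h_G$ on $\fa$.
\end{lemma}
\begin{proof}
Over an algebraic closure write $V=V_1\oplus\dots\oplus V_t$ with $V_i$ irreducible. The $V_i$ are Galois conjugate, so $S$ has the same weights on each of them. Let $h_1$ be the function attached to $\mathrm{End}(V_1)$. Then $h_G=t^2h_1$, and $h_H\le th_1$ since $\fh\subseteq\bigoplus_i\mathrm{End}(V_i)$. This settles the case $t\ge2$.

Let $t=1$. Let $\theta$ and $\theta^*$ be the highest weights of $V$ and $V^*$ for the derived algebra $\fh'$ of $\fh$. Then $\mathfrak{gl}_n=V\otimes V^*$ contains the irreducible module $U$ of highest weight $\theta+\theta^*$. Every dominant root of $\fh'$ is a weight of $V\otimes V^*$, so it lies below $\theta+\theta^*$ and is a weight of $U$. Thus all roots of $\fh'$ are weights of $U$. If $U$ does not occur in $\fh$, it occurs in $\mathfrak{gl}_n/\fh$, and $h_G-h_H\ge h_H$.

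If $U$ occurs in $\fh$, then $\fh'$ is simple, since it acts faithfully on $V$, and $\theta+\theta^*$ is its highest root. The highest root is a fundamental weight except in types $A$ and $C$. In these types we find that $V$ is the standard representation of $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$, up to duality. In the symplectic case the invariant alternating form is unique up to a scalar, so it can be taken over $F$. Hence $H$ is $G$ or is conjugate to $\GSp_n(F)$.
\end{proof}

\begin{prop}\label{P:irr}
Let $H\ne G$ act irreducibly on $F^n$. If $H$ is conjugate to $\GSp_n(F)$, assume $k\ne2$. Then $\pi|_H$ is projective.
\end{prop}
\begin{proof}
By Proposition \ref{P:ineq} we have to verify (\ref{E:intro}) for $\lambda\in\cL$. If $H$ is not conjugate to $\GSp_n(F)$, this follows from Lemma \ref{L:half}, since $h_G(\lambda)>0$.

Let $H=\GSp_n(F)$. If $k=1$, then $\cL$ is empty, so let $k\ge3$. The eigenvalues of $\lambda$ are of the form $\pm\lambda_1,\dots,\pm\lambda_{n/2}$. From $\mathfrak{gl}_n=\mathrm{Sym}^2\oplus\bigwedge^2$ we get $2h_H(\lambda)-h_G(\lambda)=\sum_i|\lambda_i|$. For $t\ge0$ let $a(t)\le n/2$ be the number of eigenvalues larger than $t$. Then
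\[\frac{h_G(\lambda)}m=\frac1m\int_0^\infty a(t)(n-a(t))\,dt\ge\frac k2\int_0^\infty a(t)\,dt=\frac k2\sum_i|\lambda_i|>\sum_i|\lambda_i|.\qedhere\]
\end{proof}

\sub
In this subsection $n=2m\ge4$, $k=2$ and $H=\GSp_{2m}(F)$. We identify $\fa$ with $\R^m$ by the coordinates $\lambda_i$ above, and rescale the inner product to be the standard one. The set $\cL$ consists of the positive multiples of the sign vectors $\lambda\in\{\pm1\}^m$. For these, $h_G(\lambda)=m^2$ and
\[e(\lambda)=h_H(\lambda)=m(m+1)/2.\]

\begin{lemma}\label{L:character}
Every extremal representation $\sigma$ of $H$ is a character.
\end{lemma}
\begin{proof}
By a \emph{presentation} we mean a surjection onto $\sigma$ from
\[\Ind_P^H\kappa=\kappa_1\times\dots\times\kappa_t\rtimes\kappa_0,\]
where $\kappa_i$, $i\ge1$, is a cuspidal representation of $\GL_{d_i}(F)$ with real exponent $s_i$, and $\kappa_0$ is a cuspidal representation of a smaller similitude group. Two of the $\kappa_i$ are \emph{linked} if they differ by $|\det|^{\pm1}$. Adjacent factors which are not linked can be interchanged.

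\textbf{Step 1: $\ex(\kappa)\in\cC_M$ for every presentation.}
As in the proof of Proposition \ref{P:ineq}, we find $\lambda\in\cL\cap\fa_M$ satisfying (\ref{E:chain}). Since $e(\lambda)=h_H(\lambda)$, we get $(\mu,\lambda)=0$, and $\gamma_0$ maximizes both $(-,\lambda)$ and $(-,\mu)$ on $\cC_M$. Then some vertex maximizes both, so $\lambda$ and $\mu$ lie in a common closed Weyl chamber. In an irreducible root system two non-zero dominant vectors have positive inner product. Hence $\mu=0$, and in passing we have seen that $t\ge1$.

\textbf{Step 2: all $s_i$ are positive.}
Apply Theorem \ref{T:criterion} with $\eta=(1^{d_1},0,\dots,0)$. We get a sign vector $\lambda\in\fa_M$, with sign $\epsilon_i$ on the $i$-th block and $\epsilon_1=1$, such that $(\ex(\kappa),\lambda)=h_H(\lambda)$. In particular
\[\sum_id_i=m,\qquad\sum_id_i\epsilon_is_i=m(m+1)/2.\]
Let $\lambda'$ be obtained from $\lambda$ by setting the $i$-th block to $0$. By Step 1,
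\[d_i\epsilon_is_i\ge h_H(\lambda)-h_H(\lambda')=d_i(d_i+1)/2.\]
So $\epsilon_is_i\ge(d_i+1)/2\ge1$ for all $i$, and $s_1>0$ in every presentation. If some $s_i$ were negative, the first such factor would be linked to none of the preceding ones and could be moved to the front. Hence all $s_i$ are positive.

\textbf{Step 3: $\kappa_t=|\cdot|$ in every presentation.}
If $\kappa_t\rtimes\kappa_0$ were irreducible, we could replace $\kappa_t$ by $\kappa_t^\vee$ after twisting $\kappa_0$, which contradicts Step 2. So it is reducible. By Shahidi's theorem \cite[Theorem 8.1]{Sh}, a positive point of reducibility for the Siegel parabolic subgroup is $1/2$ or $1$. Together with $s_t\ge(d_t+1)/2$ this gives $d_t=1$. Then $\kappa_t=|\cdot|$ by the theory of $\GSp_2=\GL_2$.

\textbf{Step 4.}
Call the $i$-th factor \emph{anchored} if there are indices $i=j_0<\dots<j_a$, $a\ge0$, such that successive factors in this chain are linked and $\kappa_{j_a}=|\cdot|$. The last factor which is not anchored would be linked to none of the later ones. Moving it to the end would contradict Step 3. So all factors are anchored. Hence $t=m$ and $\kappa_i=|\cdot|^{s_i}$ with $s_i\le m-i+1$. As $\sum_is_i=m(m+1)/2$, equality holds for all $i$. Thus $\sigma$ is the Langlands quotient of $|\cdot|^m\times\dots\times|\cdot|\rtimes\kappa_0$, which is a character.
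\end{proof}

\begin{lemma}[\emph{cf.} \cite{Ya}]\label{L:sp}
Let $H'=\Sp_{2m}(F)$. Then $H_i(H',\pi)$ is one-dimensional for $i=1$ and vanishes for $i\ne1$.
\end{lemma}
\begin{proof}
Let $I_\pm=\rho|\det|^{\pm1/2}\times\rho|\det|^{\mp1/2}$ and let $\zeta$ be the Langlands quotient of $I_+$. There are exact sequences
\[0\to\pi\to I_+\to\zeta\to0,\qquad0\to\zeta\to I_-\to\pi\to0.\]
We filter $I_\pm$ by the $H'$-orbits of $m$-dimensional subspaces of $F^{2m}$. They are classified by the dimension $a$ of the radical of the subspace.

If $0<a<m$, the unipotent radical of the stabilizer maps onto the unipotent radical of a proper parabolic subgroup of $\GL_m\times\GL_m$. The orbit does not contribute to homology, since $\rho$ is cuspidal. If $a=0$, the stabilizer is $\Sp_m\times\Sp_m$. The representation $\rho$ is projective over $\Sp_m(F)$, and being generic it has no invariant functional \cite{HR}. So this orbit does not contribute either. For $a=m$ the stabilizer is the Siegel parabolic subgroup, with modular character $|\det|^{m+1}$. We obtain
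\[H_*(H',I_\pm)=H_*\big(\GL_m(F),\rho\otimes\rho^\vee\otimes|\det|^{\pm1+m-(m+1)}\big).\]
This vanishes for $I_-$. For $I_+$ it is $\C$ in degrees $0$ and $1$ and vanishes otherwise.

The second sequence now gives $H_0(H',\pi)=0$ and $H_{i+1}(H',\pi)\cong H_i(H',\zeta)$. The first gives $H_0(H',\zeta)=\C$, so $H_1(H',\pi)=\C$. For $i\ge2$ it gives
\[H_i(H',\pi)\cong H_{i+1}(H',\zeta)\cong H_{i+2}(H',\pi).\]
These groups vanish because the homological dimension is finite.
\end{proof}

\section{Levi subgroups}
In this section $H=\GL_p(F)\times\GL_q(F)$ with $p+q=n$ and $p\ge q\ge1$.

\sub
We say that a representation $V$ of $\GL_r(F)$ has \emph{width at most} $\ell$ if the following holds for all $1\le d\le r$. Whenever some $\langle\Delta\rangle$ is a $\GL_d(F)$-quotient of the Jacquet module $J_{(d,r-d)}V$, we have $\ell(\Delta)\le\ell$. A special case of the next lemma appears in \cite[\S2]{Ch}.

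\begin{lemma}\label{L:width}
If a representation $V$ of $\GL_{r+1}(F)$ has width at most $\ell$, then its restriction to $\GL_r(F)$ has width at most $\ell+1$.
\end{lemma}
\begin{proof}
Let $V'$ be the Jacquet module of type $(d,r-d)$ of the restriction. The first $d$ entries of the last column of $\GL_{r+1}(F)$ still act on $V'$. So $V'$ is a representation of the mirabolic group $\GL_d(F)\ltimes F^d$. By \cite[\S3]{BZ}, it has a filtration as a $\GL_d(F)$-module with graded pieces $V_j\times\mathcal G_j$, $0\le j\le d$. Here $\mathcal G_j$ is the Gelfand--Graev representation of $\GL_j(F)$, and $V_j$ is a twist of the $(j+1)$-st derivative of $V'$. The unipotent radical of type $(d-j,r+1-d+j)$ acts trivially in this derivative. So, up to a twist, $V_j$ is a $\GL_{d-j}(F)$-quotient of $J_{(d-j,r+1-d+j)}V$.

Suppose that $\langle\Delta\rangle$ is a quotient of $V'$. Then it is a quotient of some $V_j\times\mathcal G_j$. By second adjointness and \S\ref{S:seg}, there are possibly empty segments with $\ell(\Delta_1)+\ell(\Delta_2)=\ell(\Delta)$ such that $\langle\Delta_1\rangle$ is a quotient of $V_j$ and $\langle\Delta_2\rangle$ is a quotient of $\mathcal G_j$. Then $\ell(\Delta_1)\le\ell$ by assumption, and $\ell(\Delta_2)\le1$ because $\langle\Delta_2\rangle$ is generic.
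\end{proof}

\begin{lemma}\label{L:short}
Let $\sigma=\sigma'\otimes\sigma''\in\Rep(H,\omega)$ be irreducible with $\Ext^i_H(\pi,\sigma)\ne0$ for some $i$. If $\sigma'$ is a constituent of $\langle\Delta_1\rangle\times\dots\times\langle\Delta_t\rangle$, then $\ell(\Delta_j)\le q+1$ for all $j$.
\end{lemma}
\begin{proof}
By Theorem \ref{T:CS}, $\pi$ is projective over $\GL_p(F)\subseteq\GL_{n-1}(F)$. This group is a closed normal subgroup of $H/Z$. If $\Hom_{\GL_p(F)}(\pi,\sigma')=0$, then $H_*(\GL_p(F),\pi\otimes\sigma^\vee)=0$, and the Hochschild--Serre spectral sequence gives $\Ext_H^*(\pi,\sigma)=0$. So $\sigma'$ is a quotient of $\pi|_{\GL_p(F)}$.

Let $\tau$ be the product of the $\langle\Delta_{j'}\rangle$ with $j'\ne j$. Then $\sigma'$ is a constituent of $\langle\Delta_j\rangle\times\tau$. The functor $\Hom_{\GL_p(F)}(\pi,-)$ is exact, so $\Hom_{\GL_p(F)}(\pi,\langle\Delta_j\rangle\times\tau)\ne0$. By Frobenius reciprocity, $\langle\Delta_j\rangle$ is a quotient of a Jacquet module of $\pi|_{\GL_p(F)}$. The non-zero Jacquet modules of $\pi$ are irreducible and generic, so $\pi$ has width at most $1$. The claim follows by applying Lemma \ref{L:width} $q$ times.
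\end{proof}

\sub
The bound on the segments replaces the inequality (\ref{E:intro}).

\begin{prop}\label{P:levi}
The restriction of $\pi$ to $H=\GL_p(F)\times\GL_q(F)$ is projective in $\Rep(H,\omega)$.
\end{prop}
\begin{proof}
Otherwise let $\sigma=\sigma'\otimes\sigma''$ be extremal. By \S\ref{S:seg} it is a quotient of $\Ind_P^H\tau$, where $P=LN$ is standard, $\tau=\bigotimes_j\langle\Delta_j\rangle$, and the centers of the $\Delta_j$ are non-decreasing within each of the two factors of $H$. Thus $P\subseteq P_{-\mu}$ for $\mu=\ex(\tau)$. The segments of $\sigma'$ have length at most $q+1$ by Lemma \ref{L:short}. Those of $\sigma''$ obviously have length at most $q$.

Apply (\ref{E:extremal}) and Theorem \ref{T:criterion} with $\eta=-\mu$. We obtain $(M,\kappa)$ and $\lambda\in\cL$ with $(\mu,\lambda)\le0$ and $(\ex(\kappa),\lambda)=e(\lambda)$. Write $\ex(\kappa)=\mu+\gamma$. Then
\begin{equation}\label{E:contra}(\gamma,\lambda)\ge e(\lambda).\end{equation}
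On the block of $L$ belonging to a segment of length $\ell$, the entries of $\gamma$ are the numbers $\frac{\ell-1}2,\frac{\ell-3}2,\dots,\frac{1-\ell}2$ in some order, all repeated equally often.

We will show that (\ref{E:contra}) is impossible. Both sides extend to functions on $\R^n$ which are invariant under adding constant vectors and are linear on each closed Weyl chamber of $G$. Modulo constants, $\lambda$ is a positive combination of the indicator vectors $1_I$ of its proper non-empty upper level sets. These lie in a common chamber. It thus suffices to prove $(\gamma,1_I)<e(1_I)$ for these $I$. Note that $m<n$, as $\cL$ is not empty.

Let $I$ have $p_1$ elements among the first $p$ indices and $q_1$ among the last $q$. Put $p_2=p-p_1$, $q_2=q-q_1$ and $n_i=p_i+q_i$. Then
\begin{equation}\label{E:eI}
2e(1_I)=(1+\tfrac1m)n_1n_2-p_1p_2-q_1q_2=p_1q_2+p_2q_1+\frac{n_1n_2}m.
\end{equation}
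Put $f(x,y)=xy/(x+y)$. Consider a block of $L$, belonging to a segment of length $\ell$, which has $x$ indices in $I$ and $y$ outside $I$. The sum of the $x$ largest entries of $\gamma$ on this block is at most $\frac\ell2f(x,y)$. Indeed, equality holds when $x$ is a multiple of $(x+y)/\ell$. In between, the sum is linear in $x$, whereas $f$ is concave. Being concave and homogeneous, $f$ is superadditive. Summing over the blocks gives
\[2(\gamma,1_I)\le(q+1)f(p_1,p_2)+qf(q_1,q_2).\]
With $t=p_1/p$ and $u=q_1/q$, and using $q\le p$, we have
\begin{align*}
qf(p_1,p_2)+qf(q_1,q_2)&=pq\,t(1-t)+q^2u(1-u)\\
&\le pq\big(t(1-t)+u(1-u)+(t-u)^2\big)=p_1q_2+p_2q_1.
\end{align*}
The remaining term satisfies $f(p_1,p_2)\le f(n_1,n_2)=n_1n_2/n<n_1n_2/m$. Comparing with (\ref{E:eI}) gives $(\gamma,1_I)<e(1_I)$, as required.
\end{proof}

\section{Proofs of Theorems \ref{T:main} and \ref{T:exception}}

\begin{proof}[Proof of Theorem \ref{T:main}]
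If $H$ acts reducibly on $F^n$, then by complete reducibility it is conjugate to a subgroup of some $\GL_p(F)\times\GL_q(F)$ with $p\ge q\ge1$. The claim follows from Proposition \ref{P:levi} by restriction. If $H$ acts irreducibly and we are not in the exceptional case, it is Proposition \ref{P:irr}. In the exceptional case $n\ge4$, since $\GSp_2=\GL_2$. By Lemma \ref{L:sp}, $\pi$ is not projective over $\Sp_n(F)$. So it is not projective in $\Rep(\GSp_n(F),\omega)$ either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exception}]
We may twist $\rho$ to be unitary. Let $H=\GSp_{2m}(F)$ and $H'=\Sp_{2m}(F)$. The subgroup $ZH'$ is normal of finite index in $H$, so restriction of Ext-groups from $H$ to $H'$ is injective. An extremal representation of $H$ is a character by Lemma \ref{L:character}, and so it is trivial on $H'$. Lemma \ref{L:sp} now shows that $i_0=1$. Consequently $\Ext^i_H(\pi,\tilde\sigma)=0$ for irreducible $\tilde\sigma$ and $i\ge1$, unless $i=1$ and $\tilde\sigma$ is a character.

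Let $\sigma$ be a non-trivial irreducible representation of $H'$. If $-1$ does not act on $\sigma$ by $\omega(-1)$, all Ext-groups vanish. Otherwise extend $\sigma$ to $ZH'$ by $\omega$. Then
\[\Ext^i_{H'}(\pi,\sigma)\cong\Ext^i_H(\pi,\Ind_{ZH'}^H\sigma).\]
The induced representation has finite length and no constituent of it is a character. So this group vanishes for $i\ge1$. For trivial $\sigma$ the claim is Lemma \ref{L:sp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Twisting does not change the restriction to $\SL_n(F)$, so we may assume that the representation is $\pi=\St_k(\rho)$. The algebraic group generated by $H$ and the center is connected reductive, proper, and not conjugate to $\GSp_n$. Apply Theorem \ref{T:main} to it and restrict to $H$, using \S\ref{S:hom}.
\end{proof}

\end{document}
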